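\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H_\omega}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\title{Semistability and lower bounds for the K-energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the semistable version of the Yau--Tian--Donaldson conjecture is false in every dimension $n\geq2$: there are K-semistable polarized manifolds whose K-energy is not bounded from below. The basic example is a smooth toric surface. It is even asymptotically Chow polystable, and its polarization is a limit of classes containing constant scalar curvature K\"ahler metrics. We also give examples without holomorphic vector fields.

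In the toric case we determine what replaces the conjecture. K-semistability is equivalent to a logarithmic lower bound for the K-energy. On toric surfaces we compute the exact coefficient of the logarithm, and obtain an algebraic characterization of the polarizations for which the K-energy is bounded from below.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $X$ is a compact complex manifold of dimension $n$, $L$ is an ample line bundle on $X$, and $\omega\in c_1(L)$ is a K\"ahler form with volume $V=\int_X\omega^n$. We write $\omega_u=\omega+\frac{\mathrm i}{2\pi}\partial\bar\partial u$, and $\HH$ is the set of smooth $u$ with $\omega_u>0$. The scalar curvature $S(\omega_u)$ is the trace of $\operatorname{Ric}\omega_u\in c_1(X)$, and $\bar S$ is its average. The Monge--Amp\`ere energy $\mathrm I$ and the K-energy $\K$ vanish at $0$ and satisfy
\[
\frac{\mathrm d}{\mathrm dt}\mathrm I(u_t)=\frac1V\int_X\dot u_t\,\omega_{u_t}^n\,,\qquad
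\frac{\mathrm d}{\mathrm dt}\K(u_t)=-\frac1V\int_X\dot u_t\,(S(\omega_{u_t})-\bar S)\,\omega_{u_t}^n\,.
\]
We measure the size of a potential by $\J(u):=\mathrm I(u)-V^{-1}\int_Xu\,\omega_u^n\geq0$.

The Yau--Tian--Donaldson program seeks to read off the behavior of $\K$ from algebraic degenerations of $(X,L)$. Darvas--Xia \cite{DX22} characterized the geodesic rays that are limits of test configurations, and singled out the behavior of the K-energy in this approximation as the remaining problem. For the \emph{slope} of the K-energy this is now understood. Building on \cite{CC21,Li22}, Trusiani \cite{Tru26} proved that a constant scalar curvature K\"ahler (cscK) metric exists exactly when $(X,L)$ is uniformly K-polystable. Related correspondences were obtained in \cite{BJ25,DZ25}, and Liu \cite{Liu26} showed that uniformity cannot be dropped.

These results concern coercivity of $\K$ and the existence of a minimizer. They leave open the semistable version of the conjecture:
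\begin{equation}\label{eq:conj}
(X,L)\text{ is K-semistable}\quad\Longleftrightarrow\quad\inf_{\HH}\K>-\infty\,.
\end{equation}
Here K-semistability means that every normal ample test configuration has non-negative Donaldson--Futaki invariant. The implication from right to left is known (see \cite{BHJ19}). The converse holds for Fano manifolds with $L=-K_X$, by a theorem of C.~Li \cite{Li17}. It also holds when $(X,L)$ degenerates smoothly to a cscK manifold \cite{Ch08,Tos12}. In general, K-semistability was recently shown to imply that the infimum of the Calabi energy is zero (\cite{LW26}, see also \cite{His26}).

\paragraph{Semistable manifolds with unbounded K-energy.}
Our main result is that \eqref{eq:conj} fails, already for toric surfaces. This is a class for which Donaldson proved the original conjecture \cite{Don09}.

\begin{theorem}\label{main:example}
For every $n\geq2$ there is a polarized toric manifold $(X,L)$ of dimension $n$ with the following properties:\\
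\textup{(i)} $(X,L)$ is K-semistable, and $(X,L^k)$ is Chow polystable for all large $k$.\\
\textup{(ii)} $c_1(L)$ is a limit of K\"ahler classes containing cscK metrics.\\
\textup{(iii)} $\inf_{u\in\HH}\sup_X|S(\omega_u)-\bar S|=0$.\\
\textup{(iv)} There are $\kappa>0$ and a smooth geodesic ray $\{u_t\}_t\subset\HH$ such that
\[
\K(u_t)=-\kappa\log t+O(1)\,,\qquad t\to\infty\,.
\]
\end{theorem}

By \cite{Zh96}, Chow polystability is equivalent to the existence of a balanced metric. Donaldson \cite{Don01} proved that cscK manifolds with discrete automorphism group have balanced metrics at all high levels. Theorem~\ref{main:example} shows that having balanced metrics at all high levels does not imply the existence of a cscK metric, or even a lower bound for $\K$. Thus the form of the conjecture based on classical geometric invariant theory fails as well.

The failure of \eqref{eq:conj} is not caused by automorphisms:

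\begin{theorem}\label{main:noaut}
For every $n\geq2$ there is a K-semistable polarized manifold of dimension $n$, with no non-zero holomorphic vector fields, whose K-energy is not bounded from below.
\end{theorem}

\paragraph{The logarithmic law.}
For toric manifolds, logarithmic decay is the worst that can happen. In the next two theorems neither the test configurations nor the potentials are assumed to be torus invariant.

\begin{theorem}\label{main:log}
A polarized toric manifold $(X,L)$ is K-semistable if and only if there is $C>0$ such that
\[
\K(u)\geq-n\log(1+\J(u))-C\,,\qquad u\in\HH\,.
\]
\end{theorem}

On surfaces the answer is exact. Let $P$ be the moment polygon. A rational chord of $P$ defines a degeneration of $X$ into two toric surfaces. We call a chord \emph{null} if the corresponding Donaldson--Futaki invariant vanishes. Section~\ref{subsec:chords} gives the precise definition, which also makes sense for irrational chords. Let $Z\subset P$ be the union of the null chords, and let
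\[
\kappa(X,L):=|Z|/|P|
\]
be the proportion of the area that they cover.

\begin{theorem}\label{main:surface}
If $(X,L)$ is a K-semistable toric surface, then
\[
\inf\{\K(u):u\in\HH,\ \J(u)\leq R\}=-\kappa(X,L)\log R+O(1)\,,\qquad R\to\infty\,.
\]
The K-energy of a polarized toric surface is bounded from below if and only if the surface is K-semistable and has only finitely many rational null chords.
\end{theorem}

In our examples $\kappa(X,L)$ can be taken arbitrarily close to $1$. The examples are not K-polystable. We do not know whether K-polystability implies a lower bound for $\K$, or whether Theorem~\ref{main:log} holds for all polarized manifolds.

\paragraph{The method and its precursors.}
The possibility that null chords sweep out a parallelogram appears in Donaldson's conjectural picture of toric degenerations \cite{Don02} and in Sz\'ekelyhidi's decomposition of semistable polygons \cite{Sze08}. We show that it occurs for a smooth polarized surface. As in Donaldson's unstable example \cite{Don02}, we use an edge whose lattice length is small compared with its width. Producing a parallelogram requires an exact rational solution of a quadratic and a cubic equation, which we obtain from the four-square theorem.

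Along the parallelogram the leading term of the Chow weight vanishes. The next term involves Dedekind sums, as is familiar from lattice point counting \cite{Pom93}. We make it positive by an arbitrarily small change of the polygon. For the passage from \emph{uniform} K-stability to Chow stability of toric varieties, see \cite{LY24}. The reduction from convex functions to chords used for Theorem~\ref{main:surface} is a quantitative form of an idea from \cite{Don02,WZ11}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the background. Theorems~\ref{main:log} and~\ref{main:surface} are proved in Section~\ref{sec:decay}. We construct the polygon in Section~\ref{sec:polygon} and prove its Chow polystability in Section~\ref{sec:chow}. Section~\ref{sec:end} contains the proofs of Theorems~\ref{main:example} and~\ref{main:noaut}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The K-energy of toric metrics}

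We refer to \cite{Gui94} and \cite[Sections~3 and~4]{Don02} for this subsection. Let $P=\{\ell_1\geq0,\dots,\ell_d\geq0\}\subset\mathbb R^n$ be a Delzant polytope with rational vertices, where each $\ell_i$ has primitive integral linear part. It defines a toric manifold $X$ with an ample $\mathbb Q$-line bundle. Replacing this bundle by a multiple does not affect K-semistability or the estimates below.

A \emph{convex function} will always mean a continuous convex function on $P$. Let $\mathrm d\sigma$ be the lattice-normalized measure on $\partial P$, and set
\[
\LL(f):=\int_{\partial P}f\dd\sigma-A\int_Pf\,,\qquad A:=\frac{\sigma(\partial P)}{|P|}=\bar S\,.
\]
A sufficiently divisible multiple of a rational piecewise affine convex function $f$ defines a toric test configuration. Its Donaldson--Futaki invariant is a positive multiple of $\LL(f)$. We call $P$ \emph{semistable} if $\LL(f)\geq0$ for all convex $f$. By approximation, K-semistability implies that $P$ is semistable.

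Let $T$ be the compact torus. Legendre transformation associates to each $T$-invariant $u\in\HH$ its symplectic potential $\phi_u$. This is a convex function, smooth with positive definite Hessian in the interior of $P$. We choose $\omega$ so that $\phi_0=\sum_i\ell_i\log\ell_i$. Another choice would change $\K$ and $\J$ by bounded amounts. If $f$ is smooth and convex on $P$, then $\phi_0+tf$, $t\geq0$, are the symplectic potentials of a smooth geodesic ray. Donaldson's formula reads
\begin{equation}\label{eq:toricK}
|P|\,\K(u)=-\int_P\log\frac{\det D^2\phi_u}{\det D^2\phi_0}+\LL(\phi_u-\phi_0)\,.
\end{equation}
We also have $\sup_Xu=\sup_P(\phi_0-\phi_u)$ and $|P|\,\mathrm I(u)=\int_P(\phi_0-\phi_u)$. Since $\J(u)$ is comparable with $\sup_Xu-\mathrm I(u)$ up to additive constants,
\begin{equation}\label{eq:toricJ}
C^{-1}\|\phi_u\|-C\leq\J(u)\leq C\|\phi_u\|+C\,,\qquad\text{where }\|f\|:=\int_P(f-\min_Pf)\,.
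\end{equation}

\subsection{Reduction to invariant potentials}

We use the following facts about the completion $(\mathcal E^1,d_1)$ of $\HH$, from \cite[Sections~3 and~4]{BDL17} and \cite[Theorem~2.17]{BBEGZ19}.
\begin{itemize}
\item $\K$ extends to a lower semicontinuous functional on $\mathcal E^1$, convex along geodesics.
\item $\J$ is continuous and convex along geodesics. It is affine along a geodesic only if the endpoints differ by a constant. The functional $\mathrm I$ is affine along geodesics.
\item The sets $\{\mathrm I=0,\ \J\leq R,\ \K\leq C\}$ are compact.
\item If $\K(u)<\infty$, there are $u_j\in\HH$ with $u_j\to u$ and $\K(u_j)\to\K(u)$.
\end{itemize}
The potentials $u_j$ are obtained by solving the Calabi--Yau equation for smooth positive densities that converge to the density of $\omega_u^n$ in $L^1$ and in entropy. If $u$ is $T$-invariant, averaging the densities over $T$ preserves both convergences, because entropy is convex and lower semicontinuous. So the $u_j$ can then be chosen $T$-invariant.

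\begin{lemma}\label{lem:invariant}
For $\epsilon>0$, the infimum of $\K+\epsilon\J$ over $\HH$ equals its infimum over the $T$-invariant elements of $\HH$.
\end{lemma}
\begin{proof}
For each $R>0$, the functional $\K+\epsilon\J$ attains its minimum on the geodesically convex set $\{\mathrm I=0,\ \J\leq R\}\subset\mathcal E^1$. Along the geodesic joining two minimizers, both $\K$ and $\J$ must be affine. Hence the minimizer is unique, and therefore $T$-invariant. Approximate it by smooth invariant potentials and let $R\to\infty$.
\end{proof}

\subsection{Chow polystability of toric manifolds}

Suppose that $kP$ has integral vertices. Put $P_k:=P\cap k^{-1}\mathbb Z^n$ and
\[
\CC_k(f):=\frac1{k^n}\sum_{\alpha\in P_k}f(\alpha)-c_k\int_Pf\,,\qquad c_k:=\frac{\#P_k}{k^n|P|}\,.
\]
The following criterion is standard (cf.\ \cite{Ono13}).

\begin{lemma}\label{lem:chowcrit}
Suppose that $\CC_k(f)\geq0$ for all convex $f$, with equality only for affine $f$. Then the projective embedding of $X$ defined by $kP$ is Chow polystable.
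\end{lemma}
\begin{proof}
Let $D\subset\mathrm{SL}(\#P_k,\mathbb C)$ be the diagonal torus. Consider a one-parameter subgroup of $D$ with weights $w:P_k\to\mathbb Z$, and let $f_w$ be the largest convex function with $f_w\leq w$ on $P_k$. By \cite{KSZ92}, its Chow weight is a positive multiple of
\[
k^{-n}\sum_{\alpha\in P_k}w(\alpha)-c_k\int_Pf_w\geq\CC_k(f_w)\,.
\]
So the weight is positive unless $w$ is affine. The subgroups with affine $w$ generate a torus that fixes the Chow form. By the Hilbert--Mumford criterion, the $D$-orbit of the Chow form is closed. The centralizer of the torus just mentioned is $D$, so the $\mathrm{SL}$-orbit is closed by Luna's criterion \cite{Lu75}.
\end{proof}

\section{The decay of the K-energy on toric manifolds}\label{sec:decay}

\subsection{The logarithmic lower bound}

\begin{lemma}\label{lem:dual}
Let $H$ be a bounded measurable field of positive semidefinite matrices on $P$, such that $\LL(f)\geq\int_P\tr(HD^2f)$ for all smooth convex $f$. There are $\delta,C>0$ such that, with $\rho_0:=\delta\prod_i\ell_i^2$,
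\[
\K(u)+\epsilon\J(u)\geq\frac1{|P|}\int_P\log\det(H+\epsilon\rho_0\Id)-C\,,\qquad u\in\HH,\ \epsilon\in(0,1]\,.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:invariant} we may assume that $u$ is $T$-invariant. Both $\rho_0$ and $\nabla\rho_0$ vanish on $\partial P$. Hence for smooth convex $f$,
\[
\int_P\rho_0\Delta f=\int_P(f-\min_Pf)\Delta\rho_0\leq\sup_P|\Delta\rho_0|\cdot\|f\|\,.
\]
This inequality and the hypothesis remain true for $f=\phi_u$. To see this, compose $\phi_u$ with homotheties of ratio $r\nearrow1$ about an interior point, and use Fatou's lemma. For small $\delta$, formulas \eqref{eq:toricK} and \eqref{eq:toricJ} then give
\[
|P|\,(\K(u)+\epsilon\J(u))\geq\int_P\Big(\tr\big((H+\epsilon\rho_0\Id)D^2\phi_u\big)-\log\det D^2\phi_u\Big)-C\,.
\]
To finish, recall that $\tr(BB')-\log\det B'\geq\log\det B+n$ for positive definite $B,B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:log}]
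If $P$ is semistable, Lemma~\ref{lem:dual} applies with $H=0$ and gives $\K+\epsilon\J\geq n\log\epsilon-C$. The choice $\epsilon=(1+\J(u))^{-1}$ yields the stated bound.

Conversely, assume the bound. By \cite{BHJ19}, each normal ample test configuration gives a path $u_t\in\HH$ with $\J(u_t)=O(t)$, such that $\lim_t\K(u_t)/t$ exists and is at most the Donaldson--Futaki invariant. The bound shows that this limit is non-negative.
\end{proof}

In particular, the proof shows that $(X,L)$ is K-semistable if and only if $P$ is semistable.

\subsection{Null chords of a semistable polygon}\label{subsec:chords}

In this subsection $n=2$ and $P$ is semistable, so $\LL$ vanishes on affine functions. A \emph{chord} is a segment $P\cap\{\ell=0\}$ meeting the interior of $P$, where $\ell$ is a non-constant affine function. It is \emph{null} if $\LL(\ell_+)=0$, where $\ell_+:=\max(\ell,0)$. This condition is unchanged if $\ell$ is replaced by $-\ell$.

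If the chord is null and $f$ is convex, then
\begin{equation}\label{eq:piece}
\LL(f\,\mathbf 1_{\{\ell>0\}})=\lim_{s\to\infty}\LL\big((f+s\ell)_+-s\ell_+\big)\geq0
\end{equation}
by dominated convergence. Taking $f$ affine shows that $\ell$ is a critical point of $\ell\mapsto\LL(\ell_+)$.

The first assertion of the next lemma is essentially contained in \cite{Sze08}. We include a proof.

\begin{lemma}\label{lem:structure}
Apart from finitely many, the null chords form finitely many parallel families. Each family has rational direction and sweeps out a parallelogram between two parallel edges of $P$. These parallelograms have disjoint interiors. If $\Pi$ is one of them, choose affine coordinates in which its null chords are the segments $\{x\}\times[0,1]$. Then for some $\alpha>0$,
\begin{equation}\label{eq:parallelogram}
\LL(f)\geq\alpha\int_\Pi y(1-y)f_{yy}\dd x\dd y\qquad\text{for all smooth convex }f\,.
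\end{equation}
\end{lemma}
\begin{proof}
Consider the chords joining two given edges. In the affine coordinates chosen below, we write $A$ times Lebesgue measure as $A'\dd x\dd y$.

If the edges are not parallel, take their lines as coordinate axes, with $P$ in the positive quadrant. For $\ell=1-x/p-y/q$ we have
\[
\LL(\ell_+)=\frac{\alpha p+\beta q}2-\frac{A'pq}6+\gamma_0+\frac{\gamma_1}p+\frac{\gamma_2}q\,.
\]
Here $\alpha,\beta>0$ are the densities of $\mathrm d\sigma$ on the two edges, and the $\gamma_i$ are constants. The critical point equations have the form $q=q_0-\gamma_1'/p^2$ and $p=p_0-\gamma_2'/q^2$, with $q_0>0$. Eliminating $q$ gives an equation of degree five in $p$. So there are only finitely many null chords of this type.

If the edges are parallel, choose rational affine coordinates in which they lie on $y=0$ and $y=1$. Then $\mathrm d\sigma=\alpha\dd x$ on both. For $\ell=p(1-y)+qy-x$,
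\[
\LL(\ell_+)=\frac\alpha2(p^2+q^2)-\frac{A'}6(p^2+pq+q^2)+(\text{an affine function of }p,q)\,.
\]
This polynomial has rational coefficients and is non-negative on the rectangle of admissible $(p,q)$. If there are infinitely many null chords, its Hessian is singular, so $\alpha-A'/3=\pm A'/6$. The null chords then lie on a line $p\mp q=\mathrm{const}$ that meets the interior of the rectangle. With the lower sign, the polynomial would be negative off this line. Hence $A'=2\alpha$, and the null chords are those on a rational line $p-q=\mathrm{const}$. They sweep out a parallelogram $\Pi$.

Apply a shear to make these chords vertical. By \eqref{eq:piece}, the parts of $P$ on either side of $\Pi$ contribute non-negatively to $\LL(f)$. Therefore
\[
\LL(f)\geq\alpha\int\Big(f(x,0)+f(x,1)-2\int_0^1f(x,y)\dd y\Big)\mathrm dx
\]
for every convex $f$, where $x$ ranges over the base of $\Pi$. Integration by parts gives \eqref{eq:parallelogram}. Applied to $f=\ell_+$, the same inequality shows that no null chord of another direction meets the interior of $\Pi$. This proves disjointness.
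\end{proof}

Away from the null chords, $\LL$ controls the whole Hessian:

\begin{prop}\label{prop:offZ}
There is a bounded function $\rho\geq0$ with $\log\rho\in L^1(P\setminus Z)$, such that $\LL(f)\geq\int_P\rho\Delta f$ for all smooth convex $f$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:structure}, the boundary of $P\setminus Z$ lies in finitely many lines. On $P\setminus Z$, let $q$ be the product of the distances to these lines, and let $q=0$ elsewhere in $\mathbb R^2$.

Consider the compact set of affine $\ell$ with $|\nabla\ell|=1$ whose zero line meets $P$. On this set, the functions $\ell\mapsto\LL(\ell_+)$ and $\ell\mapsto\max_{\{\ell=0\}}q$ are continuous and semialgebraic. The second vanishes wherever the first does. The \L{}ojasiewicz inequality \cite[Corollary~2.6.7]{BCR98} gives $\max_{\{\ell=0\}}q^M\leq C\LL(\ell_+)$ for some $M\geq3$. For small $\delta>0$, the function $\rho:=\delta q^M\in C^2_c(\mathbb R^2)$ therefore satisfies
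\begin{equation}\label{eq:rho}
|\Delta\rho|\leq A\,,\qquad\int_P\ell_+\Delta\rho=\int_{\{\ell=0\}}\rho\leq\LL(\ell_+)\,.
\end{equation}

Let $f$ be smooth and convex. Choose a finite subset of $\partial P$ containing the vertices, and let $\hat f\geq f$ be the largest convex function equal to $f$ on this subset. Given $\epsilon>0$, we can arrange that $\int_{\partial P}(\hat f-f)\dd\sigma\leq\epsilon$. The function $\hat f$ is piecewise affine, and all vertices of its cells lie on $\partial P$. Its creases are therefore chords. Hence $\hat f$ is an affine function plus a positive combination of functions $\ell_+$. By \eqref{eq:rho},
\[
\int_P\rho\Delta f=\int_Pf\Delta\rho\leq\int_P\hat f\Delta\rho+A\int_P(\hat f-f)\leq\LL(\hat f)+A\int_P(\hat f-f)\leq\LL(f)+\epsilon\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:surface}]
Write $\kappa=\kappa(X,L)$. Average the inequality of Proposition~\ref{prop:offZ} with the finitely many inequalities \eqref{eq:parallelogram}. This gives a field $H$ as in Lemma~\ref{lem:dual}, with
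\[
\det(H+\epsilon\rho_0\Id)\geq
\begin{cases}C^{-1}\rho^2&\text{on }P\setminus Z\,,\\ C^{-1}\epsilon\rho_0\,y(1-y)&\text{on each parallelogram}\,.\end{cases}
\]
Taking logarithms and integrating, we get $\K+\epsilon\J\geq\kappa\log\epsilon-C$. Hence
\begin{equation}\label{eq:lower}
\K\geq-\kappa\log(1+\J)-C\,.
\end{equation}

For the reverse bound, write the parallelograms as $\Pi_j=P\cap\{0\leq x_j\leq1\}$, with $x_j$ affine. Put $\mu(z)=\exp\big(-(z(1-z))^{-1/2}\big)$ on $(0,1)$ and $\mu=0$ elsewhere. This function is smooth, and $\log\mu\in L^1(0,1)$. Define
\begin{equation}\label{eq:direction}
f:=\sum_j\int_0^1(x_j-z)_+\,\mu(z)\dd z\,.
\end{equation}
Then $f$ is smooth and convex, and $\LL(f)=0$. Let $\{u_t\}_t$ be the geodesic ray with $\phi_{u_t}=\phi_0+tf$. The function $w_j:=(D^2\phi_0)^{-1}(\mathrm dx_j,\mathrm dx_j)$ is rational and positive in the interior of $P$, so $\log w_j$ is integrable. By \eqref{eq:toricK},
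\[
\K(u_t)=-\frac1{|P|}\sum_j\int_{\Pi_j}\log\big(1+t\mu(x_j)w_j\big)\leq-\kappa\log t+C\,.
\]
By \eqref{eq:toricJ} we have $\J(u_t)\leq C(1+t)$. Together with \eqref{eq:lower}, this proves the asymptotic formula of the theorem, and also
\begin{equation}\label{eq:ray}
\K(u_t)=-\kappa\log t+O(1)\,.
\end{equation}
Finally, Lemma~\ref{lem:structure} shows that $\kappa>0$ exactly when there are infinitely many rational null chords. A lower bound for $\K$ implies K-semistability, so the last assertion follows.
\end{proof}

\section{A Delzant polygon with a rectangle of null chords}\label{sec:polygon}

\subsection{The construction}

Our polygon has the form
\[
P=\{(x,y):|x|\leq b,\ |y|\leq h(x)\}\,,
\]
where $h>0$ is even, concave and piecewise affine, with rational slopes. Let $a(x)\geq1$ be the denominator of $h'(x)$ in lowest terms. Then $\mathrm d\sigma=\mathrm dx/a$ on the non-vertical edges.

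Set $W:=390$. Fix integers $\lambda\geq1$ and $N\geq0$, and a small rational number $e\in(0,1)$. Put $c:=\lambda+79-e$. We define $h$ first on $[0,c]$ and then on $[c,b]$.

\paragraph{The body.}
Let $\xi_1,\dots,\xi_{16}$ be distinct rational numbers in $(0,1)$, and likewise $\eta_1,\dots,\eta_{10}$. They will be chosen in Lemma~\ref{lem:balance}. The set
\[
\mathcal D:=\{79-e,\ 24\}\cup\{3\pm\eta_i\}_{i\leq10}\cup\{1\pm\xi_j\}_{j\leq16}
\]
has $54$ elements, and their sum is $195-e$. Define
\[
\tilde h(x):=195-\sum_{d\in\mathcal D}(x-c+d)_+\,,\qquad0\leq x\leq c\,.
\]
Thus $\tilde h=W/2$ on $[0,\lambda]$, its successive slopes are $0,-1,\dots,-54$, and $\tilde h(c)=e$.

We cut off the corner between the slopes $-1$ and $-2$, which lies above $c-24$. That is, we obtain $h$ from $\tilde h$ by affine interpolation over
\[
E:=[c-43,\ c-5]\,.
\]
On $E$ the function $h$ has slope $-3/2$, and it decreases from $159+e$ to $102+e$.

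\paragraph{The tail.}
If $N=0$, we put $b=c$. This case already disproves \eqref{eq:conj}; the tail is needed only for Chow polystability.

For $i=0,\dots,N-1$, put
\[
e_i:=2^{-i}e\,,\qquad q_i:=54+i\,,\qquad a_i:=\lceil W/(4e_i)\rceil\,.
\]
At stage $i$, the graph has reached height $e_i$ with slope $-q_i$. We continue it by edges with directions
\[
(a,-(q_ia+1))\,,\qquad a=a_i,\ a_i-1,\ \dots,\ 1\,,
\]
in this order. The first edge descends by $e_i/4$. The others descend by equal amounts that add up to $e_i/4$. After the last stage we stop, at a point $x=b$ with $h(b)=2^{-N}e$ and $b-c\leq e/54$. The shape of the tail does not depend on the $\xi_j$ and $\eta_i$.

\medskip
The primitive edge directions in the first quadrant are
\[
(1,0),\ (1,-1),\ (2,-3),\ (1,-2),\ (1,-3),\ \dots,\ (1,-54),\ \dots,\ (1,-54-N),\ (0,-1)\,.
\]
All consecutive determinants equal $-1$. So $P$ is a Delzant polygon with rational vertices. By construction, on $[0,b]$ we have
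\begin{equation}\label{eq:ah}
ah=\frac W2\ \text{ on }[0,\lambda]\,,\qquad\frac W2<ah<\frac{5W}6\ \text{ on }E\,,\qquad ah<\frac W2\ \text{ elsewhere}\,.
\end{equation}

Introduce the signed measure
\[
\nu:=(W/a-2h)\dd x+Wh(b)\,\delta_b\qquad\text{on }[0,b]\,.
\]
Over $\{x\geq0\}$, the push-forward of $\mathrm d\sigma-\frac2W\mathrm dx\dd y$ to the $x$-axis is $\frac2W\nu$. By \eqref{eq:ah}, $\nu$ vanishes on $[0,\lambda]$, is negative on $E$, and is positive elsewhere.

\begin{lemma}\label{lem:balance}
For every sufficiently small rational $e>0$, the numbers $\xi_j,\eta_i$ can be chosen so that $\int\mathrm d\nu=\int x\dd\nu=0$.
\end{lemma}
\begin{proof}
The measure $(W-2\tilde h)\dd x$ on $[0,c]$ has mass $\sum_{\mathcal D}d^2$. The integral of $c-x$ against it is $\frac13\sum_{\mathcal D}d^3$.

Cutting the corner replaces $a=1$ by $a=2$ on an interval of length $38$, and removes a triangle of area $19^2/2$. This adds a measure that is symmetric about $c-24$ and has mass
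\[
-19W+19^2=-7049\,.
\]
The tail and the vertical edge contribute $m_0:=\nu([c,b])$ and $m_1:=\int_{[c,b]}(c-x)\dd\nu$. These are rational numbers of size $O(e)$, independent of the $\xi_j,\eta_i$. So we need to solve
\[
\sum_{d\in\mathcal D}d^2=7049-m_0\,,\qquad\sum_{d\in\mathcal D}d^3=72\cdot7049-3m_1=507528-3m_1\,.
\]
Put $U_1:=\sum_j\xi_j^2$ and $U_2:=\sum_i\eta_i^2$. Then
\begin{align*}
\textstyle\sum d^2&=(79-e)^2+24^2+20\cdot3^2+32+2U_1+2U_2=7029+2U_1+2U_2+O(e)\,,\\
\textstyle\sum d^3&=(79-e)^3+24^3+20\cdot3^3+32+6U_1+18U_2=507435+6U_1+18U_2+O(e)\,.
\end{align*}
The equations thus become a linear system with rational right-hand sides:
\begin{equation}\label{eq:system}
2U_1+2U_2=20+O(e)\,,\qquad6U_1+18U_2=93+O(e)\,.
\end{equation}
Its solution is rational, with $U_1=\frac{29}4+O(e)$ and $U_2=\frac{11}4+O(e)$. For small $e$ we have $0<U_1<16$ and $0<U_2<10$.

By Lagrange's four-square theorem, the sphere $\sum_j\xi_j^2=U_1$ in $\mathbb R^{16}$ has a rational point. Projecting from that point shows that its rational points are dense. The points of the sphere with distinct coordinates in $(0,1)$ form a non-empty open set, which therefore contains a rational point. The same argument gives the $\eta_i$.
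\end{proof}

We fix such a choice from now on. Since $\int\mathrm d\nu=0$, we have $A=2/W$.

\subsection{Semistability}

\begin{theorem}\label{thm:polygon}
The polygon $P$ is semistable. Its null chords are exactly the chords $\{x=z\}$ with $|z|\leq\lambda$.
\end{theorem}
\begin{proof}
For $0\leq z\leq b$, put
\[
G(z):=\LL((x-z)_+)=A\int(x-z)_+\dd\nu=A\int(z-x)_+\dd\nu\,.
\]
The last equality follows from Lemma~\ref{lem:balance}. The last expression vanishes for $z\leq\lambda$ and is positive for $\lambda<z\leq c-43$. The middle expression is at least $AWh(b)(b-z)$ for $z\geq c-5$. On $E$ the function $G$ is concave, since $G''=A\nu$ there. Consequently
\begin{equation}\label{eq:G}
G=0\ \text{ on }[0,\lambda]\,,\qquad\inf_{z_0\leq z<b}\frac{G(z)}{b-z}>0\quad\text{for every }z_0\in(\lambda,b)\,.
\end{equation}

Now let $f$ be convex. Averaging $f$ over the reflections in the two axes does not change $\LL(f)$. So we may assume that $f$ is even in both variables. Write
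\begin{equation}\label{eq:split}
f(x,y)=f(x,0)+g(x,y)\,,\qquad f(x,0)=f(0,0)+\int_{[0,b)}(|x|-z)_+\dd m(z)\,,
\end{equation}
where $m$ is a positive measure. The function $g$ is non-negative, even and convex in $y$, and it vanishes for $y=0$. Therefore
\begin{equation}\label{eq:column}
\int_{-h(x)}^{h(x)}g(x,y)\dd y\leq h(x)\,g(x,h(x))\,.
\end{equation}
By \eqref{eq:ah}, this gives
\begin{equation}\label{eq:slack}
A\int_{-h(x)}^{h(x)}g(x,y)\dd y\leq\frac56\cdot\frac{g(x,h(x))+g(x,-h(x))}{a(x)}\,.
\end{equation}
Integrating in $x$, we conclude that
\begin{equation}\label{eq:certificate}
\LL(f)\geq2\int G\dd m+\frac16\int_{\partial P}g\dd\sigma\geq0\,.
\end{equation}

If $f$ is the average of the reflections of $\ell_+$ for a null chord, then $g=0$. Hence $\ell_+$ is affine in $y$, so the chord is vertical. Now apply \eqref{eq:G}.
\end{proof}

By Section~\ref{sec:decay}, the surface defined by $P$ is K-semistable, and its K-energy is unbounded from below, with
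\[
\kappa(X,L)=2\lambda W/|P|\,.
\]
This number tends to $1$ as $\lambda\to\infty$.

\section{The Chow weights of the polygon}\label{sec:chow}

In this section $k$ ranges over the positive integers for which $kP$ has integral vertices. Constants may depend on $P$, but not on $k$ or on the convex function considered. By Pick's formula,
\begin{equation}\label{eq:pick}
c_k=1+\frac A{2k}+\frac1{k^2|P|}\,.
\end{equation}
Put $z_0:=\lambda+1$ and $z_1:=\lambda+2$. The interval $[z_0,z_1+1]$ lies under the edge of slope $-1$.

\begin{theorem}\label{thm:chow}
Suppose that $N$ is so large that $\sum_{i=0}^{N-1}\frac1{55+i}\geq33$. Then for all large $k$ and all convex $f$ we have $\CC_k(f)\geq0$, with equality only for affine $f$.
\end{theorem}

We first treat the chords in and near the rectangle. This is the only place where the tail is used.

\begin{lemma}\label{lem:dedekind}
Under the same assumption, $\CC_k((x-z)_+)>0$ for all $z\in k^{-1}\mathbb Z\cap[0,z_0]$.
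\end{lemma}
\begin{proof}
Put $\psi=(x-z)_+$, and write $\{\cdot\}$ for the fractional part. The column of $P_k$ over $x$ has $2\lfloor kh(x)\rfloor+1$ points. Hence, summing over $x\in k^{-1}\mathbb Z\cap[z,b]$,
\begin{equation}\label{eq:columnsum}
\frac1{k^2}\sum_{P_k}\psi=\frac1k\sum_x2h\psi+\frac1{k^2}\sum_x\psi\,(1-2\{kh\})\,.
\end{equation}
Between consecutive columns, $2h\psi$ is quadratic with second derivative $4h'$. By the trapezoid rule, the first term equals
\[
\int_P\psi+\frac{h(b)(b-z)}k-\frac{h(z)-h(b)}{3k^2}\,.
\]
In the second term, the columns with $kh\in\mathbb Z$ correspond to the points of $P_k$ on the graph of $h$. They contribute
\[
\frac1k\int_z^b\frac\psi a\dd x+\frac{b-z}{2k^2}\,.
\]

For the other columns, consider a segment $k^{-1}(a,-p)$ joining two consecutive points of $P_k$ on the graph, and starting above $x_*$. The columns strictly between its endpoints contribute
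\[
\frac1{k^2}\sum_{i=1}^{a-1}\Big(x_*-z+\frac ik\Big)\Big(2\Big\{\frac{pi}a\Big\}-1\Big)=\frac2{k^2}\cdot\frac ak\,s(p,a)\,.
\]
Here $s(p,a)=\sum_{i=1}^{a-1}\frac ia\big(\{\frac{pi}a\}-\frac12\big)$ is the Dedekind sum, which vanishes for $a\leq2$. Let $\Sigma$ be the sum of $r\,s(p,a)$ over the edges of the tail, where $r$ is the horizontal width of the edge. Combining these terms with \eqref{eq:pick}, we obtain
\[
\CC_k(\psi)=\frac{G(z)}{2k}+\frac1{k^2}\Big(2\Sigma-\frac{h(z)-h(b)}3+\frac{b-z}2-\frac1{|P|}\int_P\psi\Big)\geq\frac{2\Sigma-65}{k^2}\,.
\]
For the inequality we used that $h\leq195$, that $\psi\leq b-z$, and that $\psi$ vanishes on half of $P$.

On the tail $p\equiv1\pmod a$, so $s(p,a)=\frac{(a-1)(a-2)}{12a}$. This is non-negative, and it is at least $a/24$ for $a\geq6$. The first edge of stage $i$ therefore contributes to $\Sigma$ at least
\[
\frac{e_i}{4(q_i+1)}\cdot\frac{a_i}{24}\geq\frac W{384(q_i+1)}>\frac1{55+i}\,.
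\]
Hence $\Sigma>33$.
\end{proof}

Far from the rectangle, a rougher estimate will be enough.

\begin{lemma}\label{lem:quadrature}
Let $Q$ be a Delzant polygon with rational vertices. There is $C>0$ such that, whenever $kQ$ has integral vertices and $F\geq0$ is convex on $Q$,
\[
\frac1{k^2}\sum_{Q_k\setminus\partial Q}F+\frac1{2k^2}\sum_{Q_k\cap\partial Q}F\geq\int_QF-\frac C{k^3}\sum_{Q_k\cap\partial Q}F\,.
\]
\end{lemma}
\begin{proof}
By uniform approximation we may assume that $F$ is smooth. Take a smooth partition of unity $\{\chi_v\}$ on $Q$, indexed by the vertices, such that $\chi_v$ vanishes near the edges not containing $v$. In unimodular coordinates $(x,y)$ at $v$, the function $\Phi=\chi_vF$ extends by zero to a smooth function on $[0,\infty)^2$.

For a smooth compactly supported function $\varphi$ on $[0,\infty)$, we have
\[
T_k\varphi:=\frac{\varphi(0)}{2k}+\frac1k\sum_{j\geq1}\varphi(j/k)=\int_0^\infty\varphi+\frac1{2k^2}\int_0^\infty\{kx\}(1-\{kx\})\varphi''(x)\dd x\,.
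\]
Convexity gives $\Phi_{xx}\geq-C(|F_x|+F)$. Along a horizontal slice of $Q$ with endpoints $p,q$, it also gives $\int(|F_x|+F)\leq C(F(p)+F(q))$. The same holds in the vertical direction.

At any point of $\partial Q$, the value of $F$ is at most the sum of its values at the two neighboring points of $Q_k\cap\partial Q$. These neighbors are at distance $O(1/k)$. Applying the formula for $T_k$ in each variable therefore gives
\[
(T_k\otimes T_k)\Phi\geq\int_Q\Phi-\frac C{k^3}\sum_{Q_k\cap\partial Q}F\,.
\]
Now sum over $v$. The resulting weights on the left are $k^{-2}$ in the interior, $\frac12k^{-2}$ on the edges, and $\frac14k^{-2}$ at the vertices. Since $F\geq0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chow}]
The functional $\CC_k$ is invariant under the reflections in the axes. Moreover, a sum of convex functions is affine only if each summand is. So it suffices to show that $\CC_k(f)>0$ when $f$ is even in both variables, $f(0,0)=0$ and $f\not\equiv0$.

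With the notation of \eqref{eq:split}, we have $f=\psi+\theta+g$ on $\{x\geq0\}$, where
\[
\psi(x):=\int_{[0,z_0)}(x-z)_+\dd m(z)\,,\qquad\theta(x):=\int_{[z_0,b)}(x-z)_+\dd m(z)\,.
\]
Let $\psi_k$ and $\theta_k$ be their piecewise affine interpolations at the points $x_j=j/k$. Cut the right half of $P$ into
\[
R:=P\cap\{0\leq x\leq z_1\}\,,\qquad Q:=P\cap\{x\geq z_1\}\,.
\]
Let $\CC_k^R$ and $\CC_k^Q$ be the corresponding parts of $\CC_k$, with the points on $x=0$ and $x=z_1$ given half weight. Then $\CC_k(f)=2\CC_k^R(f)+2\CC_k^Q(f)$.

\medskip\noindent\emph{Step 1: the estimate on $R$.}
Here $h_j:=h(x_j)$ belongs to $k^{-1}\mathbb Z$, and $|h_{j+1}-h_j|\leq1/k$. For $|\tau|\leq1$, bound $f$ by its affine interpolation along the segment from $(x_j,\tau h_j)$ to $(x_{j+1},\tau h_{j+1})$. Then integrate over the trapezoid between the two columns. The integral $\int g(x_j,y)\dd y$ appears with coefficient $\frac1k\big(\frac13+\frac{h_{j+1}}{6h_j}\big)$, and similarly for the other column. Therefore
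\[
\int_Rf\leq\int_R(\psi_k+\theta_k)+\frac1k{\sum_j}'\Big(1+\frac1{3kh_j}\Big)\int_{-h_j}^{h_j}g(x_j,y)\dd y\,,
\]
where the prime indicates half weight at the two ends.

In each column, the trapezoid rule gives
\[
\frac1k\sum_yg(x_j,y)\geq\int_{-h_j}^{h_j}g(x_j,y)\dd y+\frac{g(x_j,h_j)}k\,.
\]
Since $h_j\leq W/2$, formula \eqref{eq:pick} shows that for large $k$,
\[
\Big(c_k\Big(1+\frac1{3kh_j}\Big)-1\Big)h_j\leq\frac1{2k}+\frac1{3k}+\frac C{k^2}\leq\frac6{7k}\,.
\]
Combining the last three estimates with \eqref{eq:column}, we get
\[
\CC^R_k(f)\geq\CC_k^R(\psi_k+\theta_k)+\frac{B_R}{14k}\,,\qquad B_R:=\frac1k\sum_{0\leq x_j\leq z_1}g(x_j,h_j)\,.
\]
On $[0,z_1]$, the functions $\theta,\theta'$ and the total mass of $\theta''$ are bounded by $C\theta(b)$. By the trapezoid rule in $x$, it follows that $\CC_k^R(\theta_k)$ differs from $\frac1{2k}\LL(\theta\mathbf 1_R)$ by at most $Ck^{-2}\theta(b)$. Thus
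\begin{equation}\label{eq:R}
\CC_k^R(f)\geq\CC_k^R(\psi_k)+\frac{\LL(\theta\mathbf 1_R)}{2k}+\frac{B_R}{14k}-\frac{C\theta(b)}{k^2}\,.
\end{equation}

\medskip\noindent\emph{Step 2: the estimate on $Q$.}
On $\{x\geq z_0\}$ the function $\psi=\psi_k$ is affine. So $F:=f-\psi=\theta+g$ is convex and non-negative there. Let $\Gamma:=\partial P\cap Q$, and let $B_Q$ be the trapezoid sum for $\int_\Gamma F\dd\sigma$ with nodes $P_k\cap\Gamma$. By convexity,
\[
B_Q\geq\int_\Gamma F\dd\sigma\geq C^{-1}\int_QF\,.
\]
On the remaining edge $\{x=z_1\}$ of $Q$ we have $F\leq F(p)$, where $p:=(z_1,h(z_1))$. The polygon $Q$ is Delzant, so Lemma~\ref{lem:quadrature} and \eqref{eq:pick} give
\[
\CC_k^Q(F)\geq\frac1{2k}\Big(B_Q-A\int_QF\Big)-\frac C{k^2}\big(B_Q+F(p)\big)\,.
\]
By convexity, $F(p)$ is at most the average of $F$ over the points $p\pm\frac jk(1,-1)$, $1\leq j\leq k$. Hence $F(p)\leq B_R+B_Q+\theta(b)$. For large $k$ we deduce
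\[
\CC_k^Q(F)\geq\frac1{2k}\Big(\Big(1-\frac Ck\Big)\int_\Gamma F\dd\sigma-A\int_QF\Big)-\frac C{k^2}\big(B_R+\theta(b)\big)\,.
\]
Substitute $F=\theta+g$ and apply \eqref{eq:slack} to $g$. This yields
\begin{equation}\label{eq:Q}
\CC_k^Q(f)\geq\CC_k^Q(\psi_k)+\frac{\LL(\theta\mathbf 1_Q)}{2k}+\frac1{14k}\int_\Gamma g\dd\sigma-\frac C{k^2}\big(B_R+\theta(b)\big)\,.
\end{equation}

\medskip\noindent\emph{Step 3: conclusion.}
By \eqref{eq:G}, we have $\LL(\theta)=\int_{[z_0,b)}G\dd m\geq C^{-1}\theta(b)$. Adding \eqref{eq:R} and \eqref{eq:Q}, we find that for $k$ beyond a bound independent of $f$,
\[
\frac12\CC_k(f)\geq\CC_k(\psi_k)+\frac1{Ck}\Big(\theta(b)+B_R+\int_\Gamma g\dd\sigma\Big)\,.
\]
The function $\psi_k$ is a non-negative combination of the functions in Lemma~\ref{lem:dedekind}, and the coefficients add up to $m([0,z_0))$. So the right-hand side is non-negative. If it vanishes, then $m=0$ and $g$ vanishes at all vertices of $P$. This forces $f\equiv0$.
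\end{proof}

\section{The counterexamples}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{main:example}]
First let $n=2$. Take $N$ as in Theorem~\ref{thm:chow}, and let $(X,L)$ correspond to an integral multiple of $P$ with integral vertices. K-semistability follows from Theorem~\ref{thm:polygon} and the proof of Theorem~\ref{main:log}. Chow polystability follows from Theorem~\ref{thm:chow} and Lemma~\ref{lem:chowcrit}. This proves (i), while (iv) is \eqref{eq:ray}.

For (ii), replace $(U_1,U_2)$ in Lemma~\ref{lem:balance} by $(U_1+\epsilon,U_2-\epsilon)$, with $\epsilon>0$ small and rational. By the density of rational points on the spheres, we can choose the new $\xi_j,\eta_i$ to converge to the old ones as $\epsilon\to0$. The fan is unchanged. Now $\int\mathrm d\nu=0$ and $\int x\dd\nu=4\epsilon$, so
\[
G(z)=4A\epsilon+A\int(z-x)_+\dd\nu\,.
\]
The proof of \eqref{eq:G} shows that $G>0$ on $[0,b)$. By \eqref{eq:certificate}, $\LL(f)>0$ for every non-affine convex $f$, and $\LL$ vanishes on affine functions by symmetry. Donaldson's theorem \cite{Don09} states that a polarized toric surface with these two properties has a cscK metric. This proves (ii).

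For (iii), given $K\in C^\infty(P)$, put $\LL_K(f)=\int_{\partial P}f\dd\sigma-\int_PKf$. Call $K$ \emph{uniformly stable} if $\LL_K$ vanishes on affine functions and, for some $\delta>0$,
\[
\LL_K(f)\geq\delta\int_{\partial P}f\dd\sigma\qquad\text{for all convex }f\geq f(0,0)=0\,.
\]
Chen--Li--Sheng proved that the scalar curvature of any toric K\"ahler metric is uniformly stable \cite{CLS14}. They also proved that on a toric surface, every positive uniformly stable $K$ is the scalar curvature of a toric metric in the given class \cite{CLS18}. Since $\LL\geq0$ on convex functions, $(1-\epsilon)A+\epsilon S(\omega)$ is positive and uniformly stable for small $\epsilon>0$. Letting $\epsilon\to0$ gives (iii).

For $n>2$, take the product with $n-2$ copies of $\mathbb P^1$, carrying the round metric. Properties (ii), (iii) and (iv) pass to the product. K-semistability follows from (iii), by Donaldson's lower bound for the Calabi energy \cite{Don05}.

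It remains to check that the hypothesis of Lemma~\ref{lem:chowcrit} holds for the product. It holds for $[0,1]$: the average over $k+1$ equally spaced points is a convex combination of the trapezoid sum and the average over the two endpoints. For a product, apply the inequalities one factor at a time. If equality holds, then taking each factor last in turn shows that $f$ is affine on every slice parallel to a factor. Being convex, $f$ is then affine.
\end{proof}

\begin{remark}
The function \eqref{eq:direction} is a uniform limit of rational piecewise affine convex functions $f_j$ of $x$, with creases in $[-\lambda,\lambda]$. These satisfy $\LL(f_j)=0$. The ray of $f_j$ stays within $t\sup_P|f-f_j|$ of $u_t$. So the ray of Theorem~\ref{main:example} belongs to the closure of test configurations studied in \cite{DX22}, and the approximation preserves the slope of the K-energy. The divergence of $\K$ is not detected by these slopes.
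\end{remark}

\begin{proof}[Proof of Theorem~\ref{main:noaut}]
Let $(X,L)$ be the surface above. Let $Y$ be the smooth toric surface obtained by restoring the four corners cut off over $\pm E$. Then $X$ is the blowup of $Y$ at four fixed points.

The surface $Y$ dominates the blowup of $\mathbb P^1\times\mathbb P^1$ at its four torus-fixed points. So every holomorphic vector field on $Y$ comes from the torus.

Let $p_\pm\in Y$ be the two fixed points corresponding to the corners with $x=c-24$. Choose non-fixed points $q_\pm$ on the invariant curves corresponding to the edges of slope $\mp1$ that end at these corners. Define $X'$ by blowing up $q_\pm$ in place of $p_\pm$, keeping the other two points. The infinitesimal stabilizers of $q_\pm$ are spanned by the normals $(1,\pm1)$. Their intersection is zero, so $X'$ has no non-zero holomorphic vector fields.

Let $\gamma$ be the one-parameter subgroup in the $x$-direction, oriented so that $\gamma(\tau)q_\pm\to p_\pm$ as $\tau\to0$. Blow up $Y\times\mathbb C$ along the four disjoint sections traced out by the chosen points under $\gamma(\tau)$. This gives a smooth $\mathbb C^*$-equivariant family $\mathcal X\to\mathbb C$, with $X_0=X$ and $X_\tau\simeq X'$ for $\tau\neq0$. The bundle $L$ is a pullback from $Y$ twisted by exceptional divisors, so it extends equivariantly to $\mathcal X$. By openness of ampleness, it induces a polarization $L'$ of $X'$.

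Every positively curved metric on $L$ extends smoothly to $\mathcal X$, and stays positively curved on nearby fibers. So property (iii) of Theorem~\ref{main:example} holds for $(X',L')$. By \cite{Don05}, $(X',L')$ is K-semistable.

Extend the metric defining $\omega$ in this way, and let $\omega_\tau$ be its curvature on $X_\tau$. Pulling back by the $\mathbb C^*$-action, we regard $\omega_\tau$, for $\tau=\exp(-t)$ and $t$ large, as a path of K\"ahler metrics on $X'$. Along this path,
\[
\frac{\mathrm d}{\mathrm dt}\K_{X'}(\omega_\tau)=-\frac1V\int_{X_\tau}\vartheta\,(S(\omega_\tau)-\bar S)\,\omega_\tau^2\,,
\]
where $\vartheta$ is a smooth function on $\mathcal X$ whose restriction to $X_0$ is an affine function of $x$. The right-hand side is smooth in $\tau$. At $\tau=0$ it is a Futaki invariant of $X$, which vanishes because $\LL$ vanishes on affine functions. It is therefore $O(\exp(-t))$, and $\K_{X'}(\omega_\tau)$ has a finite limit $K_0$ as $t\to\infty$.

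Finally, extend any $u\in\HH$ to a smooth function on $\mathcal X$. For small $\tau$, its restriction to $X_\tau$ is a K\"ahler potential for $\omega_\tau$. Its K-energy relative to $\omega_\tau$ tends to $\K_X(u)$. The cocycle property of the K-energy gives
\[
\inf\K_{X'}\leq K_0+\K_X(u)\,.
\]
Since $u$ is arbitrary, $\inf\K_{X'}=-\infty$.

For $n>2$, take the product of $X'$ with $n-2$ canonically polarized curves of genus two, carrying their hyperbolic metrics. The product has no non-zero holomorphic vector fields, and its K-energy is unbounded from below. It satisfies property (iii) of Theorem~\ref{main:example}, so it is K-semistable.
\end{proof}

\end{document}
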